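\documentclass[a4paper,10pt,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{subsection}

\newcommand{\para}[1]{\par\bigskip\refstepcounter{subsection}\noindent
 \textsc{\thesubsection\ #1}\ ---\ }
\newcommand{\readme}{\noindent\textsc{Readme.}\ ---\ }
\newenvironment{stmt}[1]{\para{#1.}\itshape}{\par}
\newenvironment{proof}{\par\smallskip\noindent\emph{Proof.}\ }{\hfill$\square$\par}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Qbar}{\bar{\QQ}}
\newcommand{\Qtr}{\QQ^{\mathrm{tr}}}
\newcommand{\HdR}{\mathrm{H}_{\mathrm{dR}}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\SL}{\mathrm{SL}}
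\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\covol}{\mathrm{covol}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\cA}{\mathscr{A}}
\newcommand{\cD}{\mathscr{D}}
\newcommand{\cF}{\mathscr{F}}
\newcommand{\cP}{\mathscr{P}}
\newcommand{\cZ}{\mathscr{Z}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}

\begin{document}
\begin{center}\Large\scshape
On linear independence of the $p$-adic periods\\ of a K3 surface
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\bigskip

\section{Introduction}

\para{Main result.}
We prove the following theorem (theorem~\ref{K3}).

\smallskip
{\narrower\itshape\noindent
Let $X$ be a polarised K3 surface over $\Qbar$ with good reduction $\bar X$ at
a place above an odd prime~$p$. Assume that the transcendental part $T$ of its
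cohomology has only scalar Hodge endomorphisms. Let $\xi$ be a divisor class on
$\bar X$ with totally real coefficients that does not come from~$X$. Then the
$p$-adic period $\pair{\xi}{\eta}$ is non-zero for every non-zero
$\eta\in\Fil^1T_{\dR}$.\par}
\smallskip

\noindent
The next three paragraphs describe (\textit{i})~the numbers $\pair{\xi}{\eta}$;
(\textit{ii})~the r\^ole of the coefficients; and (\textit{iii})~the statement
about abelian varieties that lies behind the theorem.

\para{$p$-adic periods.}\label{periods}
Fix an embedding $\Qbar\hookrightarrow\CC_p$. A line bundle on $\bar X$ has a
crystalline Chern class, which the isomorphism of Berthelot--Ogus~\cite{BO}
places in $\HdR^2(X/\Qbar)\otimes\CC_p$. Its cup product with an algebraic de
Rham class $\eta$ is a number in~$\CC_p$. These numbers are the $p$-adic periods
of Andr\'e~\cite{An95}; see Ancona--Fr\u{a}\c{t}il\u{a}~\cite{AF} for the
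analogue of Grothendieck's period conjecture in this setting.

Let $\omega$ be a non-zero regular $2$-form on~$X$. Then $\pair{\xi}{\omega}$ is
the obstruction to lifting~$\xi$: by~\cite{BO} it vanishes precisely when a
multiple of $\xi$ comes from~$X$. Hence, if $\xi_1,\dots,\xi_m$ are independent
in $\Pic(\bar X)/\Pic(X)$, the numbers $\pair{\xi_i}{\omega}$ are linearly
independent over~$\QQ$.

\para{Totally real coefficients.}
For logarithms of algebraic numbers, the step from rational to algebraic
coefficients is the theorem of Baker and Brumer~\cite{Ba,Br}. One expects that
the same step can be made for the numbers $\pair{\xi_i}{\omega}$. Let
$\Qtr\subset\Qbar$ be the field of all totally real numbers. Our theorem says
that these numbers are linearly independent over~$\Qtr$, and that this remains
true if $\omega$ is replaced by any non-zero element of $\Fil^1T_{\dR}$. Read in
the other variable, it says that the periods of $\xi$ against a basis of
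$\Fil^1T_{\dR}$ are linearly independent over~$\Qbar$.

We do not reach arbitrary algebraic coefficients for~$\xi$. The proof counts
vectors in a definite quadratic space over the field of coefficients, and this
requires the field to be totally real.

\para{Lifting at one embedding.}
Let a totally real field $F$ act on an abelian variety $A$ with good
reduction~$\bar A$. The obstruction to lifting an $F$-linear endomorphism of
$\bar A$ has one component for each embedding of~$F$. Theorem~\ref{main} shows
that for special endomorphisms, under a Hodge-theoretic condition, the vanishing
of one component forces the vanishing of all of them. There is no condition on
$p$ or on the Newton polygon. Here are two further consequences.
\begin{enumerate}
\item Let $A_1$ and $A_2$ have dimension $[F:\QQ]$, and assume that they are not
both of \textsc{cm}~type. An $F$-linear homomorphism $\bar A_1\to\bar A_2$ that
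respects the Hodge filtrations at a single embedding of $F$ lifts up to isogeny
(theorem~\ref{RM}).
\item Let $A$ have dimension $2[F:\QQ]$ and endomorphism algebra~$F$, and let
$\lambda\mid p$. If the Frobenius polynomial is not a square, then the local
$\lambda$-adic representation at $p$ is not an orthogonal sum of two planes
(corollary~\ref{GSp4}).
\end{enumerate}

\para{Related work.}
With rational coefficients, the lifting criteria above are due to Berthelot and
Ogus~\cite{BO}. Costa and Sert\"oz~\cite{CS} turn the obstruction into an
algorithm. The closest published results with irrational coefficients that I
know are those of Hida~\cite{Hi} and Zhao~\cite{Zh}. They prove the local
indecomposability of the ordinary $\lambda$-adic representations of
non-\textsc{cm} abelian varieties with real multiplication. For good reduction
this corresponds to the case of theorem~\ref{RM} in which $A_1=A_2$ and the
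homomorphism is Frobenius.

For $p$-adic logarithms of points, non-vanishing at a single embedding follows
from the $p$-adic analytic subgroup theorem; see
Burungale--Skinner--Wan~\cite{BSW}. The numbers $\pair{\xi}{\omega}$ are not
known to be logarithms of algebraic points on an algebraic group, so that
theorem is not available to us.

Several ideas in the proof are borrowed. Isogenous abelian varieties serve as
interpolation points in the proof of the Mahler--Manin conjecture~\cite{BDGP}.
Enlarging a lattice by a definite summand is a form of Zarhin's trick;
compare~\cite{Ch,MP}. The map of double coset spaces in section~\ref{sec:coll}
is the one used to study representations of quadratic forms, as in~\cite{EV}.
Encoding a $p$-adic subspace in a lattice, as in lemma~\ref{mink}, is familiar
from the subspace theorem~\cite{FW}.

\para{Organisation of the paper.}
Section~\ref{sec:cliff} introduces Clifford systems and states the lifting
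theorem. Section~\ref{sec:coll} constructs the interpolation points, and
section~\ref{sec:coord} collects the estimates that we need at these points.
Section~\ref{sec:alg} contains the transcendence argument. In
section~\ref{sec:app} we deduce the results stated above. A short
`\textsc{Readme}' opens each section.

\para{Outline of the proof.}
We construct a finite set of abelian varieties isogenous to a large power
of~$A$. They have small height, and at almost every place above $p$ each of them
has the same reduction as many others. Those with a common reduction are well
distributed on a $p$-adic sphere in the moduli space, whose position is
determined by~$\xi$.

Linear relations among the periods of $\xi$ place all these spheres inside
formal germs that are defined over~$\Qbar$. We take a modular form that vanishes
to high order along the germs. A Schwarz lemma on the spheres and the product
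formula show that it vanishes on the germs identically. This forces the germs to
be algebraic, and their monodromy then shows that the relations have a
Hodge-theoretic origin.

\para{Terminology and notation.}
We fix embeddings of $\Qbar$ into $\CC$ and~$\CC_p$, with $|p|=1/p$ on~$\CC_p$.
Reduction always refers to the latter embedding. We write $\End^0$ and $\Hom^0$
for $\End\otimes\QQ$ and $\Hom\otimes\QQ$. The height of a tuple of algebraic
numbers is its absolute logarithmic affine height. Its \emph{house} is the
largest complex absolute value of a conjugate of an entry. The bilinear form of
a quadratic form $Q$ is normalised by $\pair{x}{x}=Q(x)$.

\section{Clifford systems}\label{sec:cliff}

\readme
We isolate the property of the Kuga--Satake construction that the proof uses,
and state theorem~\ref{main}. The notation of \S\ref{setup} and
\S\ref{enlarge} stays in force until~\S\ref{mainprf}.

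\para{}\label{BOcrit}
Let $A$ be a polarised abelian variety over $\Qbar$ with good
reduction~$\bar A$, and let $\dagger$ be the adjoint for the polarisation. Let
$F\subset\End^0(A)$ be a totally real field of degree~$n$ on which $\dagger$ is
trivial. Put $V=\mathrm{H}_1(A(\CC),\QQ)$. Let $\HdR(A)$ be the first de Rham
homology, and $\Fil\subset\HdR(A)$ its Hodge filtration. A subscript $\sigma$
denotes the component at an embedding $\sigma\colon F\to\Qbar$.

The algebra $\End^0(\bar A)$ acts on $V\otimes\QQ_\ell$ for $\ell\ne p$, and on
$\HdR(A)\otimes\CC_p$. By theorem~3.15 of~\cite{BO}, an element of
$\End^0(\bar A)$ lies in $\End^0(A)$ if and only if it preserves~$\Fil$.

\para{Definition.}
A \emph{Clifford system} is an $F$-linear Hodge substructure
$W\subset\End_F(V)$ such that $w^\dagger=w$ and $w^2\in F$ for all $w\in W$. We
put $Q(w)=w^2$.

The form $\mathrm{tr}(xy^\dagger)$ is, up to sign, a polarisation of $\End(V)$.
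Hence $Q$ is non-degenerate. Hodge classes on abelian varieties are absolutely
Hodge~\cite{De82}. Therefore $W$ has a de Rham realisation $W_{\dR}$
over~$\Qbar$, and $W\otimes\QQ_\ell$ is stable under an open subgroup of the
Galois group that does not depend on~$\ell$. We abbreviate $(W_{\dR})_\sigma$
to~$W_\sigma$.

\begin{stmt}{Lemma}\label{K3type}
An element of $W_\sigma\otimes\CC_p$ preserves $\Fil_\sigma$ if and only if it
is orthogonal to $\Fil^1W_\sigma$. If $\Fil^1W_\sigma\ne0$, then it is spanned
by one isotropic vector $\omega_\sigma$, and $\Fil_\sigma=\ker\omega_\sigma$.
\end{stmt}
\begin{proof}
Since $Q$ is a non-degenerate pairing of Hodge structures, $\Fil^0W_\sigma$ is
the orthogonal complement of $\Fil^1W_\sigma$. This is the first claim. Let
$0\ne\omega\in\Fil^1W_\sigma$, and choose $\omega'$ with
$\pair{\omega}{\omega'}=1$. From $\omega^2=0$ and
$\omega\omega'+\omega'\omega=2$ we get $\ker\omega=\mathrm{im}\,\omega$. As
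$\mathrm{im}\,\omega\subset\Fil_\sigma\subset\ker\omega$, this space
is~$\Fil_\sigma$. If $\Fil^1W_\sigma$ had dimension at least~$2$, then $\omega'$
would anticommute with one of its non-zero elements. It would then
preserve~$\Fil_\sigma$, contradicting the first claim.
\end{proof}

\para{Definition.}
An element $\xi\in\End^0(\bar A)$ is \emph{special} if its realisations lie in
$W\otimes\QQ_\ell$ for all $\ell\ne p$ and in $W_{\dR}\otimes\CC_p$.

An embedding $\tau\colon F\to\Qbar$ is \emph{faithful} if every $F$-linear Hodge
substructure of $\End_F(V)$ whose $\tau$-component has type $(0,0)$ is itself of
type~$(0,0)$.

\begin{stmt}{Theorem}\label{main}
Let $W$ be a Clifford system, let $\xi\in\End^0(\bar A)$ be special, and let
$\tau$ be a faithful embedding. If $\xi$ preserves $\Fil_\tau$, then
$\xi\in\End^0(A)$.
\end{stmt}
\begin{proof}
See \S\ref{mainprf}.
\end{proof}

\para{}\label{setup}
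Fix a Clifford system $W$ of dimension $r$ over $F$, and a special element
$\xi\notin\End^0(A)$. Let $\Sigma$ be the set of embeddings $\sigma$ for which
$\xi$ does not preserve~$\Fil_\sigma$. It is non-empty by~\S\ref{BOcrit}. The
element $d=\xi^2=\xi\xi^\dagger$ lies in $F$, and it is totally positive because
the Rosati involution is positive.

After an isogeny we may assume that $A$ is principally polarised. Fix an integer
$m\ge3$ prime to~$p$. Let $K$ be a number field that contains all conjugates of
$F$, and over which $A$, its polarisation, its endomorphisms, its $m$-torsion
points and the realisations of $W$ are defined. Let $v$ be the place of $K$ given
by $\Qbar\subset\CC_p$. We take $K$ so large that $A$ has good reduction at $v$
and $\xi$ is defined over the residue field. From now on de Rham spaces are
taken over~$K$. We give $\Gal(\Qbar/K)$ its Haar probability measure.

\para{}\label{enlarge}
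Put $k=40n(2r+1)$ and $M=2^{k+1}$. Choose symmetric, pairwise anticommuting
matrices $e_0,\dots,e_k\in\mathrm{Mat}_M(\ZZ)$ with $e_i^2=1$. For instance, let
$e_i$ be the tensor product of $i$ factors
$\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)$, one factor
$\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$, and $k-i$ identity
matrices. Put $B=A^M$ and $L=F^k$. The map
\[
(w,z)\longmapsto w\otimes e_0+\textstyle\sum_{i\ge1}z_i\otimes e_i
\]
makes $\tilde W=W\oplus L$ into a Clifford system for $B$, with
$Q(w,z)=Q(w)+\sum z_i^2$. The space $P=F\xi\oplus L$ is totally positive
definite, and it is contained in $\End^0(\bar B)$.

Consider the $F$-groups $I=\Spin(P)$ and $J=\Spin(L)$. They act on vectors by
conjugation, and $J$ is the stabiliser of $\xi$ in~$I$. The even Clifford algebra
of $P$ is simple, so $I(F)$ embeds in $\End^0(\bar B)^\times$. All these spin
groups preserve the polarisation, because $\dagger$ induces the reversal on the
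Clifford algebra.

\section{Isogenous abelian varieties with a common reduction}\label{sec:coll}

\readme
Only \S\ref{groups} and proposition~\ref{collide} are used later. We compare two
class numbers to show that many points share a reduction. A count of lattice
points then shows that these points are spread out $p$-adically.

\para{}\label{groups}
Choose a prime $\ell\nmid mp$ with $\ell\equiv1\pmod 4$ that splits completely
in~$F$, and a prime $\fl\mid\ell$ of~$F$. Thus $F_\fl=\QQ_\ell$. We take $\ell$
so large that the following hold: the Tate module $\Lambda_0=T_\ell B$ is stable
under $\mathcal{O}_F$; the lattice $W_\circ=W_\fl\cap\End(T_\ell A)$ is
unimodular; the $\fl$-component of $\xi$ lies in $W_\circ$; and $d$ is a unit
at~$\fl$. Put $\tilde W_\circ=W_\circ\oplus\ZZ_\ell^k$.

We let $\Spin(\tilde W_\fl)$ act on $V_\ell B$ through the $\fl$-component. The
stabiliser of $\tilde W_\circ$ in this group lies in the Clifford algebra
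of~$\tilde W_\circ$, so it preserves~$\Lambda_0$. The Galois group acts on
$W_\circ$ by isometries and commutes with~$J(F_\fl)$.

Put $P_p=(\mathcal{O}_F\xi\oplus\mathcal{O}_F^k)\otimes\ZZ_p$. Let
$\cK_p\subset I(F\otimes\QQ_p)$ be a torsion-free compact open subgroup that
preserves~$P_p$. It will be taken sufficiently small in lemma~\ref{padic} and
in~\S\ref{small}. Let $\Gamma_I$ be the group of $\gamma\in I(F)\cap\cK_p$ that
preserve all components of the prime-to-$p$ Tate module of $B$ other than the one
at~$\fl$, and that act trivially on~$B[m]$. Put $\Gamma_J=\Gamma_I\cap J(F)$.
Since $P$ is definite, $\Gamma_I$ and $\Gamma_J$ are torsion-free cocompact
lattices in $I(F_\fl)$ and~$J(F_\fl)$.

Let $N=\ell^a$ be a large power of~$\ell$, and let $R$ be the largest power of
$p$ with $R\le N^{1/4n}$. The letters $c,C$ and the symbols $\ll$, $\asymp$ refer
to positive constants that do not depend on~$N$.

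\begin{stmt}{Proposition}\label{collide}
For all large $N$ there is a non-empty set $\cF$ of at most $N^C$ self-dual
lattices $\Lambda\subset V_\ell B$, with
$N^C\Lambda_0\subset\Lambda\subset N^{-C}\Lambda_0$, that has the following
property. Let $\Lambda\in\cF$. For all $h\in\Gal(\Qbar/K)$ outside a set of
measure at most $R^{-1/4}$, the set
\[
\{\gamma^{-1}\xi \mid \gamma\in\Gamma_I,\ \gamma h\Lambda\in h\cF\}
\]
meets at least $R^{nk-1/2}$ cosets of $RP_p$.
\end{stmt}
\begin{proof}
See \S\ref{constr} through \S\ref{collideprf}.
\end{proof}

\para{Construction.}\label{constr}
Let $w_1,\dots,w_r$ be a basis of~$W_\circ$. Choose a hyperbolic unimodular
sublattice $\mathfrak{H}\subset\ZZ_\ell^k$ of rank~$2r$, and a basis
$y_1,\dots,y_r$ of a maximal isotropic summand of~$\mathfrak{H}$. Put
\[
g=\exp\bigl(N^{-1}\textstyle\sum_i w_iy_i\bigr)\in\Spin(\tilde W_\fl),
\qquad \fL=g\tilde W_\circ.
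\]
The commutator with $\sum w_iy_i$ is an integral operator on $\tilde W_\circ$
with cube zero. It sends $w\in W_\fl$ to $-2\sum\pair{w_i}{w}y_i$, and it kills
the complement $\mathfrak{H}^\perp$ of $\mathfrak{H}$ in~$\ZZ_\ell^k$. Hence, for
every $h\in\Gal(\Qbar/K)$, the unimodular lattice $\fL_h=h\fL$ satisfies
\begin{equation}\label{meet}
\fL_h\cap W_\fl=NW_\circ,\qquad
\fL_h\cap L_\fl=\fL\cap L_\fl\supset\mathfrak{H}^\perp\oplus N^2\mathfrak{H}.
\end{equation}
Let $S_h$ be the stabiliser of $\fL_h$ in~$I(F_\fl)$. It preserves
$hg\Lambda_0$. The group $S=S_h\cap J(F_\fl)$ does not depend on~$h$, and it
contains the congruence subgroup of level~$N^4$. Therefore
\[
Y=\Gamma_J\backslash J(F_\fl)/S
\]
has at most $N^C$ elements. The non-empty fibres of the map
$Y\to\Gamma_I\backslash I(F_\fl)/S_h$ will be called \emph{$h$-classes}.

We will use Witt's theorem over $\ZZ_\ell$ (\S4 of~\cite{Kn}): an isometry
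between primitive sublattices of a unimodular lattice extends to the whole
lattice. Note also that the image of a spin group in the orthogonal group over
$\QQ_\ell$ has index at most~$8$.

\begin{stmt}{Lemma}\label{fewclasses}
The number of $h$-classes is $\ll N^{r-k}\,\#Y$, uniformly in~$h$.
\end{stmt}
\begin{proof}
The groups $\Gamma_I$ and $\Gamma_J$ are torsion-free. So the two double coset
spaces have cardinalities proportional to $1/\vol(S)$ and $1/\vol(S_h)$. The
ratio $\vol(S_h)/\vol(S)$ is proportional to the volume of $S_h\xi$ for the
invariant measure $dx/dQ$ on the quadric $Q=d$ in~$P_\fl$. We must show that this
volume is $\gg N^{k-r}$.

Write $W_\circ=\ZZ_\ell\xi\perp W_1$. The lattice $\fM=\fL_h\cap P_\fl$ is the
orthogonal complement in $\fL_h$ of the primitive sublattice~$NW_1$. Its
discriminant group is therefore $(\ZZ/N^2)^{r-1}$. Thus
$\vol(\fM)\asymp N^{1-r}$, and $\fM=\fM_0\perp\fM_1$ with $\fM_0$ unimodular of
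rank $k+2-r$.

Consider the vectors $x\in\fM$ with $Q(x)=N^2d$ whose $\fM_0$-component is
primitive. By Hensel's lemma they form a set of volume $\gg N^{1-r}$ for $dx/dQ$.
For each such $x$, the lattice $NW_1\oplus\ZZ_\ell x$ is primitive in $\fL_h$ and
isometric to~$NW_\circ$. By Witt's theorem there is an isometry of $\fL_h$ that
fixes $W_1$ and sends $N\xi$ to~$x$. Hence $S_h\cdot N\xi$ has volume
$\gg N^{1-r}$. Division by $N$ multiplies the measure by~$N^{k-1}$.
\end{proof}

\para{}
Choose a fractional ideal $\mathfrak{a}$ prime to $p\fl$ such that, away
from~$\fl$, the orbit $\Gamma_I\xi$ lies in
$\mathfrak{a}\xi\oplus\mathfrak{a}^{\oplus k}$. For $b\in J(F_\fl)$, define
$\mathcal{O}_F$-lattices $L_b\subset L$ and $P_{b,h}\subset P$ as follows. Away
from $\fl$ they agree with $\mathfrak{a}^{\oplus k}$ and
$\mathfrak{a}\xi\oplus\mathfrak{a}^{\oplus k}$. Their components at $\fl$ are
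$b(\fL\cap L_\fl)$ and $N^{-1}b(\fL_h\cap P_\fl)$. We view them as Euclidean
lattices by means of $\mathrm{tr}_{F/\QQ}Q$. The previous proof gives
\begin{equation}\label{covol}
\covol(P_{b,h})\asymp N^{-(k+2-r)}.
\end{equation}
Fix a fundamental domain $\Omega=\bigsqcup_i b_iJ(\ZZ_\ell)$ for~$\Gamma_J$. Call
$b\in\Omega$ \emph{round} if the dual of $L_b$ has no non-zero vector of length
at most~$N^{-1/2n}$.

\begin{stmt}{Lemma}\label{round}
For large $N$, at least half of the elements of $Y$ have a round representative.
\end{stmt}
\begin{proof}
Haar measure on $\Omega$ maps to the uniform measure on~$Y$. So it suffices to
show that $b=b_i\kappa$ is round for most $\kappa\in J(\ZZ_\ell)$.

Let $L'$ be the lattice that agrees with the dual of $L_b$ away from $\fl$, and
with $b_i\ZZ_\ell^k$ at~$\fl$. It does not depend on $N$ or~$\kappa$.
By~\eqref{meet}, the $\fl$-component of the dual of $L_b$ lies in
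$b(\ZZ_\ell^k+N^{-2}\mathfrak{H})$. A non-zero dual vector $x$ of length at most
$N^{-1/2n}$ therefore has exact denominator $\fl^s$ with respect to~$L'$, for
some $1\le s\le2a$.

The minimum of $\fl^{-s}L'$ is $\gg\ell^{-s/n}$. So there are
$\ll\ell^{sk}N^{-k/2}$ candidates for~$x$. By Witt's theorem, the
$J(\ZZ_\ell)$-orbit of a primitive vector modulo $\ell^s$ has
$\gg\ell^{s(k-1)}$ elements. At most $\ell^{2rs}$ of them come
from~$\mathfrak{H}$. The proportion of $\kappa$ for which $b$ is not round is
thus
\[
\ll\sum_{s\le2a}\ell^{s(2r+1)}N^{-k/2}\ll N^{4r+2-k/2},
\]
which tends to~$0$.
\end{proof}

\begin{stmt}{Lemma}\label{count}
Let $b$ be round. A coset of $RP_p$ contains $\ll N^{k-r}R^{-nk+1/10}$ vectors
$x\in P_{b,h}$ with $Q(x)=d$.
\end{stmt}
\begin{proof}
By Mahler's transference theorem, the successive minima of $L_b$ are
$\ll N^{1/2n}$. We have $P_{b,h}\cap L=\fl^{-a}L_b$, and the projection of
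$P_{b,h}$ to $F\xi$ contains $\mathfrak{a}\fl^{-a}\xi$. The ideal $\fl^{-a}$
contains a non-zero element of house $\ll N^{-1/n}$. Hence the successive minima
of $P_{b,h}$ are $\ll N^{-1/2n}\le R^{-2}$.

Let $x_0$ be one of the vectors to be counted. Let $\mathfrak{b}$ be the
$\mathcal{O}_F\otimes\ZZ_p$-module generated by $Q(P_p)$. If $x$ is another such
vector, then $2\pair{x_0}{x-x_0}=-Q(x-x_0)$. So $x-x_0$ lies in
\[
P'=\{y\in P_{b,h}\mid y\in RP_p,\ 2\pair{x_0}{y}\in R^2\mathfrak{b}\}.
\]
Since $Q(x_0)=d$, the index of $P'$ in $P_{b,h}$ is $\asymp R^{n(k+2)}$. The
successive minima of $P'$ are~$\ll1$.

By Minkowski's second theorem over $F$ (appendix~C of~\cite{BG}), there is a
primitive $\mathcal{O}_F$-submodule $\Pi\subset P'$ of rank~$2$, spanned over $F$
by vectors of bounded length, with $\covol(\Pi)\ll\covol(P')^{2/(k+1)}$. The
quadric $Q=d$ is bounded, and the successive minima of $P'/\Pi$ are~$\ll1$. So
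the number of cosets of $\Pi$ in $x_0+P'$ that meet the quadric is
\[
\ll\covol(\Pi)/\covol(P')\ll\covol(P')^{-(k-1)/(k+1)}.
\]

Each such coset contains $\ll N^{1/k}$ points of the quadric. Indeed, these
points lie on a circle in an affine plane over~$F$. Its centre $o$ has height
$\ll\log N$. Identify $\Pi\otimes\QQ$ with a totally imaginary quadratic
extension of~$F$, so that $Q$ is a multiple of the norm. Fix a point $x_1\ne o$
among those counted. For any other point $x$, the quotient $(x-o)/(x_1-o)$ has
norm $1$ and trace $2\pair{x-o}{x_1-o}/Q(x_1-o)$. These traces have a common
denominator $q\le N^C$. Hence $q(x-o)/(x_1-o)$ generates an integral ideal
dividing~$q^2$, and this ideal determines it up to a root of unity. The divisor
bound gives the claim.

By~\eqref{covol}, the total number of vectors is
\[
\ll N^{1/k}\bigl(N^{k+2-r}R^{-n(k+2)}\bigr)^{(k-1)/(k+1)}
\ll N^{k-r}R^{-nk}N^{(2r+1)/k}.
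\]
Finally, $N^{(2r+1)/k}=N^{1/40n}\ll R^{1/10}$.
\end{proof}

\para{Proof of proposition~\ref{collide}.}\label{collideprf}
Put $\epsilon=R^{-1/4}$. By lemma~\ref{fewclasses} there is a number
$\mu\gg N^{k-r}$ such that there are at most $\#Y/\mu$ different $h$-classes, for
every~$h$. Start with the set of $y\in Y$ that have a round representative~$b_y$.
Say that $y$ is \emph{$h$-isolated} if its $h$-class has fewer than
$\epsilon\mu/4$ members in the current set. As long as some $y$ is $h$-isolated
for a set of $h$ of measure greater than~$\epsilon$, delete it.

For fixed $h$, at most $\epsilon\,\#Y/4$ elements are $h$-isolated at the moment
of their deletion. Integrating over $h$, we see that at most $\#Y/4$ elements are
deleted. By lemma~\ref{round}, a non-empty set $Y_0$ remains. Put
$\cF=\{b_yg\Lambda_0\mid y\in Y_0\}$. The bounds on $\cF$ hold because $\Omega$
is compact and $g^{\pm1}$ have denominators at most~$N^C$.

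Let $y\in Y_0$, and assume that $y$ is not $h$-isolated in~$Y_0$. For $y'\in Y_0$
in the $h$-class of~$y$, write $b_{y'}=\gamma b_yu$ with $\gamma\in\Gamma_I$ and
$u\in S_h$. Then
\[
\gamma\cdot hb_yg\Lambda_0=hb_{y'}g\Lambda_0,\qquad
\gamma^{-1}\xi=b_yu\xi\in P_{b_y,h}.
\]
The vector $\gamma^{-1}\xi$ determines $\Gamma_J\gamma$. Since
$S_h\cap J(F_\fl)=S$, it also determines~$y'$. We have thus found
$\gg R^{-1/4}N^{k-r}$ distinct vectors. By lemma~\ref{count} they meet
$\gg R^{nk-7/20}$ cosets of~$RP_p$. \hfill$\square$

\section{Period coordinates}\label{sec:coord}

\readme
We expand modular forms at the points of section~\ref{sec:coll}, in coordinates
given by the Hodge filtration. We bound the heights of the coefficients and the
orders of vanishing, and we prove a $p$-adic Schwarz lemma.

\para{}
Let $\cA$ be the moduli variety over $K$ of principally polarised abelian
varieties of dimension $\dim B$ with level-$m$ structure. Let $\cP\to\cA$ be the
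bundle whose fibre at $B'$ consists of the symplectic isomorphisms
$e\colon\HdR(B)\to\HdR(B')$ that respect the Hodge filtrations. Both varieties
have natural smooth models over the valuation ring of~$v$.

By the Kodaira--Spencer isomorphism, for each $X\in\mathfrak{sp}(\HdR(B))$ there
is a unique vector field $\partial_X$ on $\cP$ with
$\nabla_{\partial_X}e=e\circ X$, where $\nabla$ is the Gauss--Manin connection.
Commuting elements give commuting vector fields. (See~\cite{Fo} for a study of
these fields.) Fix Siegel modular forms $\phi_0,\phi_1,\dots$ over~$K$, finite in
number and of one weight, that embed $\cA$ in projective space. We view them as
regular functions on~$\cP$.

A self-dual lattice $\Lambda\subset V_\ell B$ defines a point $B_\Lambda$ of
$\cA(\Qbar)$, together with an $\ell$-power quasi-isogeny $B\to B_\Lambda$. The
de Rham realisation of this quasi-isogeny lifts $B_\Lambda$ to a point
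$\tilde B_\Lambda\in\cP(\Qbar)$.

\para{}\label{coords}
Let $\sigma\in\Sigma$, and let $\omega_\sigma$ be as in lemma~\ref{K3type}.
Choose an isotropic vector $\omega'_\sigma\in W_\sigma$ with
$\pair{\omega_\sigma}{\omega'_\sigma}=1$, and let $W^0_\sigma$ be the orthogonal
complement of these two vectors. Put
$U=\bigoplus_{\sigma\in\Sigma}(W^0_\sigma\oplus L_\sigma)$. For
$u=(u_\sigma)\in U$ we write $u_\sigma=(x_\sigma,z_\sigma)$, and we put
\[
\omega_\sigma(u)=\omega_\sigma+u_\sigma-\tfrac12Q(u_\sigma)\omega'_\sigma,
\qquad X(u)=\tfrac12\textstyle\sum_\sigma u_\sigma\omega'_\sigma .
\]
The first formula identifies $U$ with an open part of a product of quadrics. The
elements $X(u)\in\mathfrak{sp}(\HdR(B))$ commute with each other, and
$\exp X(u)$ conjugates $\omega_\sigma$ into~$\omega_\sigma(u)$.

The flows of the fields $\partial_{X(u)}$ from $\tilde B_\Lambda$ define a formal
map $\tilde\Psi_\Lambda\colon(U,0)\to\cP$. Its projection $\Psi_\Lambda$ to $\cA$
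is an immersion. Parallel transport identifies the Hodge filtration at
$\Psi_\Lambda(u)$ with
\begin{equation}\label{filu}
\bigoplus_{\sigma\in\Sigma}\ker\omega_\sigma(u)\ \oplus\
\bigoplus_{\sigma\notin\Sigma}\Fil_\sigma\ \subset\ \HdR(B).
\end{equation}
For $h\in\Gal(\Qbar/K)$ we have $h(\tilde\Psi_\Lambda)=\tilde\Psi_{h\Lambda}$. In
particular, if $\Lambda\in\cF$, then $\tilde\Psi_\Lambda$ is defined over a
number field of degree at most~$N^C$.

\begin{stmt}{Lemma}\label{heights}
Let $\Lambda\in\cF$. Consider all monomials of degree $D$ in the series
$\phi_i\circ\tilde\Psi_\Lambda$. The tuple of their Taylor coefficients of order
at most $t$ has height $\ll(D+t)\log(N(D+t))$.
\end{stmt}
\begin{proof}
The Faltings height of $B_\Lambda$ is $\ll\log N$, and hence so is its height
in~$\cA$; see~\cite{Fa}. We claim that the same bound holds for
$\tilde B_\Lambda$.

Choose a smooth projective compactification of $\cA$ with normal crossings
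boundary. The local monodromies are unipotent, since $m\ge3$. Give Deligne's
canonical extension of the de Rham bundle an adelic metric. Consider the Hecke
correspondence formed by pairs of self-dual lattices with
$\ell\Lambda'\subset\Lambda''\subset\ell^{-1}\Lambda'$. Its universal
quasi-isogeny is a flat isomorphism of de Rham bundles. On a compactification to
which both projections extend, it is therefore an isomorphism of canonical
extensions. Hence its norms are bounded by constants that equal $1$ at almost all
places. By the Cartan decomposition, $\Lambda$ is reached from $\Lambda_0$ in
$\ll\log N$ steps of this correspondence. This proves the claim.

Cover $\cP$ by finitely many affine open subsets. On each of them, the $\phi_i$
and the fields $\partial_X$ are given by fixed polynomials in a fixed set of
coordinates. The lemma follows by differentiating at most $t$ times and
evaluating at~$\tilde B_\Lambda$.
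\end{proof}

\begin{stmt}{Lemma}\label{padic}
Let $\cD\subset U\otimes\CC_p$ be a sufficiently small closed polydisc
around~$0$, and let $\cK_p$ be sufficiently small in terms of~$\cD$. After
multiplying the $\phi_i$ by a fixed power of~$p$, the following hold for all
self-dual~$\Lambda$.
\begin{enumerate}
\item The series $\phi_i\circ\tilde\Psi_\Lambda$ converge on $\cD$ and are
bounded by~$1$.
\item Every $\gamma\in\Gamma_I$, acting on the quadrics, preserves~$\cD$, and
$\Psi_{\gamma\Lambda}(\gamma u)=\Psi_\Lambda(u)$.
\end{enumerate}
\end{stmt}
\begin{proof}
The points $\tilde B_\Lambda$ are $p$-integral, because $\ell\ne p$. The
functions $\phi_i$, and the fields $\partial_{X(u)}$ for $u$ in a basis of~$U$,
become integral after multiplication by a fixed power of~$p$. So the Taylor
series of the flows converge on a polydisc that does not depend on~$\Lambda$.
This gives point~1. We may also arrange that $\Psi_\Lambda(u)$ is congruent to
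$B_\Lambda$ modulo $p^2$ for $u\in\cD$. Parallel transport is then the
crystalline identification. By Grothendieck--Messing theory~\cite{Me},
$\Psi_\Lambda(u)$ is the unique lift of $B_\Lambda\bmod p^2$ with Hodge
filtration~\eqref{filu}.

A fixed power of $p$ multiplies every endomorphism of $\bar B$ into an
endomorphism of $B\bmod p^2$ (\S1.1 of~\cite{Ka}). For small $\cK_p$, each
$\gamma\in\Gamma_I$ is therefore a prime-to-$p$ quasi-isogeny of $B\bmod p^2$. It
induces an isomorphism $B_\Lambda\to B_{\gamma\Lambda}$ modulo~$p^2$ that
respects polarisations and level structures. This isomorphism carries the
filtration~\eqref{filu} for $u$ to the one for~$\gamma u$. Point~2 follows from
uniqueness.
\end{proof}

\para{Germs.}\label{germs}
For $\sigma\in\Sigma$ put $E_\sigma=W_\sigma/K\omega_\sigma$. Write $(x,s)$ for
the class of $x-\frac12s\omega'_\sigma$, where $x\in W^0_\sigma$. The image of
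$\omega_\sigma(u)$ in $E_\sigma$ is $(x_\sigma,Q(u_\sigma))$. Since
$\pair{\xi_\sigma}{\omega_\sigma}\ne0$, the image of $\xi_\sigma$ spans a line of
the form
\[
\Xi_\sigma=K_v\cdot(\theta_\sigma,1)\subset E_\sigma\otimes K_v .
\]
Call a subspace $E'=\bigoplus_{\sigma\in\Sigma}E'_\sigma$ of
$E=\bigoplus_{\sigma\in\Sigma}E_\sigma$ \emph{admissible} if no $E'_\sigma$ lies
in the hyperplane $s=0$. For admissible $E'$, let $\cZ(E')$ be the germ at $0$ of
\[
\{u\in U\mid (x_\sigma,Q(u_\sigma))\in E'_\sigma\text{ for all }\sigma\in\Sigma\}.
\]
It is smooth, with tangent space
$\bigoplus_\sigma(E'_\sigma\cap W^0_\sigma)\oplus L_\sigma$. In particular it has
positive dimension.

\begin{stmt}{Lemma}\label{mult}
Let $\Theta$ be a form of degree $D\ge2$. If
$\Theta(\phi)\circ\tilde\Psi_\Lambda$ is non-zero on $\cZ(E')$, then its order
along $\cZ(E')$ is at most~$D^C$. The constant does not depend on $\Theta$,
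$\Lambda$ or~$E'$.
\end{stmt}
\begin{proof}
Work over~$\CC$. For $(\vartheta_\sigma,1)\in E'_\sigma$ and
$z_\sigma\in L_\sigma$ with $Q(z_\sigma)\ne0$, consider the curve
\[
u_\sigma(\lambda)=\frac{\lambda^2\vartheta_\sigma+\lambda z_\sigma}
{\lambda^2Q(\vartheta_\sigma)+Q(z_\sigma)} .
\]
These curves lie in $\cZ(E')$, and they fill an open subset of every small
representative of this germ. So the function is non-zero on one of them.

Adjoin $\lambda$ and the inverses of the denominators to the coordinates of an
affine chart of~$\cP$. The image of the curve is then a non-singular trajectory
of a polynomial vector field, of bounded degree $q$, on an affine space of
bounded dimension~$e$. By a theorem of Gabrielov~\cite{Ga}, a polynomial of
degree $D'$ that is non-zero on such a trajectory vanishes on it to order at most
$2^{2e-1}\sum_{i=1}^e(D'+(i-1)(q-1))^{2e}$. Here $D'\ll D$.
\end{proof}

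\begin{stmt}{Lemma}\label{schwarz}
Let $\varphi$ be a power series in $e$ variables over $\CC_p$ that converges and
is bounded by $1$ on the closed polydisc of radius~$p$. Let
$\mathcal{S}\subset\ZZ_p^e$ meet at least $\lambda p^{je}$ classes modulo~$p^j$.
Let $b>0$, and put $G=b\lambda p^j$. Assume that at each point of $\mathcal{S}$
the Taylor coefficients of $\varphi$ of order less than $b$ have absolute value
at most $p^{-(j+1)G}$. Then $|\varphi|\le p^{-G}$ on the closed unit polydisc.
\end{stmt}
\begin{proof}
(Compare~\cite{Ro}.) Let $\mathcal{B}$ be a polydisc of radius $p^{-i}$ with
centre in~$\ZZ_p^e$. Rescale $\mathcal{B}$ to the unit polydisc, and normalise
$\varphi$ to have norm $1$ on it. Let $\bar\varphi_{\mathcal{B}}$ be the
reduction, and $\deg\mathcal{B}$ its degree.

Let $\mathcal{B}'\subset\mathcal{B}$ be one of the $p^e$ polydiscs of the next
level. Let $\mu$ be the multiplicity of $\bar\varphi_{\mathcal{B}}$ at the
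corresponding point of~$\mathbb{F}_p^e$. Expansion at the centre of
$\mathcal{B}'$ gives $\deg\mathcal{B}'\le\mu\le\deg\mathcal{B}$ and
$\|\varphi\|_{\mathcal{B}'}\ge p^{-\mu}\|\varphi\|_{\mathcal{B}}$. The
multiplicities of a non-zero polynomial at the points of $\mathbb{F}_p^e$ add up
to at most $p^{e-1}$ times its degree~\cite{DKSS}. So
$\sum_{\mathcal{B}'}\deg\mathcal{B}'\le p^{e-1}\deg\mathcal{B}$.

Suppose that $\|\varphi\|>p^{-G}$ on the unit polydisc~$\mathcal{B}_0$. Then
$\deg\mathcal{B}_0<G$. Hence $\|\varphi\|_{\mathcal{B}}>p^{-(j+1)G}$ for all
$\mathcal{B}$ of level~$j$. If such a $\mathcal{B}$ meets $\mathcal{S}$, it
follows that $\deg\mathcal{B}\ge b$. Summation gives
$b\lambda p^{je}\le p^{j(e-1)}\deg\mathcal{B}_0$, so that
$\deg\mathcal{B}_0\ge G$. This is a contradiction.
\end{proof}

\section{Algebraicity of a germ}\label{sec:alg}

\readme
This section is the core of the paper. It is devoted to the following theorem.

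\begin{stmt}{Theorem}\label{alg}
For $\sigma\in\Sigma$, let $E^\sharp_\sigma\subset E_\sigma$ be a $K$-subspace
with $\Xi_\sigma\subset E^\sharp_\sigma\otimes K_v$. There are an admissible
subspace $E'\subset\bigoplus E^\sharp_\sigma$ and a self-dual lattice $\Lambda$
such that the Zariski closure of $\Psi_\Lambda(\cZ(E'))$ in $\cA$ has the same
dimension as~$\cZ(E')$.
\end{stmt}

\para{Choice of the subspace.}\label{choice}
The lines $\Xi_\sigma$ may be very well approximated by $K$-subspaces that do not
contain them. We allow for this in the choice of~$E'$.

Consider $K$-subspaces $E'=\bigoplus E'_\sigma$ with
$E'_\sigma\subset E^\sharp_\sigma$, and fix coordinates on the~$E_\sigma$. Say
that $E'$ has \emph{size at most $H$} if each $E'_\sigma$ has a basis of integral
vectors of house at most~$e^H$. Let $\delta(E')$ be the maximum over $\sigma$ of
the distance from $(\theta_\sigma,1)$ to $E'_\sigma\otimes K_v$.

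Let $d_0$ be the least dimension with the following property: for every $\nu$
there are a number $H\ge\nu$ and a subspace $E'$ of dimension $d_0$ and size at
most $H$, with $\delta(E')\le\exp(-H^\nu)$. The dimension of
$\bigoplus E^\sharp_\sigma$ has this property, so $d_0$ exists. By minimality
there is a number $\nu_0\ge1$ such that
\begin{equation}\label{measure}
\delta(E'')>\exp(-H_1^{\nu_0})
\end{equation}
whenever $\dim E''<d_0$, $H_1\ge\nu_0$, and $E''$ has size at most~$H_1$.

Let $\nu$ be large, and choose $H$ and $E'$ as in the definition of~$d_0$. Put
$\delta=\exp(-H^\nu)$. Then $E'$ is admissible; put $\cZ=\cZ(E')$. Choose $N$
such that $R\asymp H^{32\nu_0}$, and put
\[
\rho=R^{1/8},\qquad\epsilon=R^{-1/4},\qquad\alpha=[K_v:\QQ_p]/[K:\QQ].
\]
Constants below may depend on~$\nu_0$, but not on $\nu$, $H$ or~$E'$. We have
$\log N\ll\log H$. For any given $C$ we may therefore assume that
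$\delta\le\exp(-N^C)$.

\begin{stmt}{Lemma}\label{mink}
Each $E'_\sigma$ has a basis of integral vectors that have house at most
$\exp(\alpha\rho-H^2)$ and lie within $v$-adic distance $e^{-\rho}$
of~$\Xi_\sigma$.
\end{stmt}
\begin{proof}
Let $\fM$ be the lattice of integral vectors of $E'_\sigma$ within distance
$e^{-\rho}$ of~$\Xi_\sigma$. Suppose that the lemma fails. By transference there
is then a non-zero $K$-linear form $\psi$ on $E'_\sigma$ that maps $\fM$ into the
inverse different of~$K$, and whose archimedean norms are
$\ll\exp(H^2-\alpha\rho)$.

By Minkowski's theorem there is a non-zero $\lambda\in\mathcal{O}_K$ with
$|\lambda|_v\le e^{-\rho}$ and house $\ll e^{\alpha\rho}$. Multiplication by
$\lambda$ sends the integral vectors of $E'_\sigma$ into~$\fM$. So the values of
$\lambda\psi$ on the given basis of $E'_\sigma$ have bounded denominators and
house $\ll\exp(H^2+H)$. In particular $\ker\psi$ has size $\ll H^2$, and one of
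these values has $v$-adic absolute value at least $\exp(-CH^2)$.

Let $y\in E'_\sigma\otimes K_v$ be within $\delta$ of $(\theta_\sigma,1)$. A
fixed multiple of $y$ lies in the closure of~$\fM$, so
$|\lambda\psi(y)|_v\ll e^{-\rho}$. It follows that $y$ is within
$\exp(CH^2-\rho)$ of $\ker\psi\otimes K_v$. Replace $E'_\sigma$ by $\ker\psi$. We
obtain a subspace $E''$ of dimension $d_0-1$ and size $\ll H^2$, with
$\delta(E'')\le e^{-\rho/2}$. Since $\rho\asymp H^{4\nu_0}$, this
contradicts~\eqref{measure}.
\end{proof}

\para{The auxiliary form.}\label{aux}
Let $\cF$ be as in proposition~\ref{collide}, and fix $\Lambda_1\in\cF$. Put
$e=\dim\cZ$. Assume, for a contradiction, that the Zariski closure of
$\Psi_{\Lambda_1}(\cZ)$ has dimension greater than~$e$. Then there are $e+2$ of
the $\phi_i$ that satisfy no homogeneous relation on it. Let $\Theta$ be a form
of degree $D$ in these, with unknown coefficients in~$\ZZ$. Put
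$f_\Lambda=\Theta(\phi)\circ\tilde\Psi_\Lambda$.

We require that $f_\Lambda|_{\cZ}$ has order at least $D$ for all
$\Lambda\in\cF$. There are $\gg D^{e+1}$ unknowns. There are at most $N^CD^e$
equations, counted with the degrees of their fields of definition. The germ $\cZ$
is parametrised by solving one quadratic equation for each~$\sigma$, with
coefficients of height $\ll H$. So the coefficients of order at most $D$ of this
parametrisation have joint height $\ll DH$.

Take $D=N^C$ with $C$ large enough. Lemma~\ref{heights} and Siegel's lemma
(\S2.9 of~\cite{BG}) give a solution $\Theta\ne0$ of height $\ll DH$. Let $t$ be
the least order of $f_\Lambda|_{\cZ}$ for $\Lambda\in\cF$. As
$f_{\Lambda_1}|_{\cZ}\ne0$, lemma~\ref{mult} gives
\[
D\le t\le N^C .
\]
The germ $\cZ$ is defined over~$K$. Hence $f_{h\Lambda}|_{\cZ}$ has order at
least $t$ for all $\Lambda\in\cF$ and all $h\in\Gal(\Qbar/K)$. From now on,
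$\Lambda\in\cF$ is a lattice at which the order equals~$t$.

\para{A non-zero algebraic number.}\label{number}
Write $z_\sigma=(z'_\sigma,z_{\sigma,k})$ and $s_\sigma=Q(u_\sigma)$. By means of
the relations
\begin{equation}\label{subst}
z_{\sigma,k}^2=s_\sigma-Q(x_\sigma)-Q(z'_\sigma),
\end{equation}
we can write $f_\Lambda$ uniquely as a sum $\sum z^\mu\Phi_{\mu,b}(x,s)$. Here
$z^\mu$ is a monomial of degree at most $1$ in each $z_{\sigma,k}$, and
$\Phi_{\mu,b}$ is a form of degree $b$ on~$E$.

All the functions $x$, $s$, $z$ vanish at the origin, and $f_\Lambda|_{\cZ}$ has
order~$t$. So there is a pair $(\mu,b)$ with $|\mu|+b\le t$ such that
$\Phi=\Phi_{\mu,b}$ is non-zero on~$E'$. The form $\Phi$ only involves Taylor
coefficients of $f_\Lambda$ of order at most~$2t$. By lemma~\ref{heights} it has
height $\ll tH$.

Choose a combination $y\in E'$ of the vectors of lemma~\ref{mink}, with integer
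coefficients in $[0,t]$, such that $\Phi(y)\ne0$. The places that do not lie
above $v$ contribute at most
\begin{equation}\label{away}
t(\alpha\rho-H^2)+CtH
\end{equation}
to the normalised sum of the logarithms of the absolute values of~$\Phi(y)$. The
places above $v$ contribute $\alpha\int\log|h\Phi(y)|\,dh$. By
lemma~\ref{padic}, $|h\Phi(y)|\le C^t$ for all~$h$. We will show that
\begin{equation}\label{gain}
|h\Phi(y)|\le C^t\exp\bigl(-(1-\epsilon)t\rho\bigr)
\end{equation}
for all $h$ outside the exceptional set of proposition~\ref{collide}.

\para{Smallness along a sphere.}\label{small}
Fix such an~$h$, and put $f=f_{h\Lambda}$. For $\sigma\in\Sigma$ choose
$\xi'_\sigma\in W_\sigma\otimes K_v$ within $O(\delta)$ of~$\xi_\sigma$, with
image in $E'_\sigma\otimes K_v$. After scaling we may assume that
$Q(\xi'_\sigma)=Q(\xi_\sigma)$. Let $(\theta'_\sigma,1)$ span the image
of~$\xi'_\sigma$. The product of the reflections in $\xi_\sigma$ and
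$\xi_\sigma+\xi'_\sigma$ is an isometry $\kappa_\sigma$ that sends $\xi_\sigma$
to~$\xi'_\sigma$. It fixes $L_\sigma$, and it is within $O(\delta)$ of the
identity.

Let $\gamma\in\Gamma_I$ satisfy $\gamma h\Lambda\in h\cF$. By lemma~\ref{padic},
$f\circ\gamma^{-1}$ is $f_{\gamma h\Lambda}$ times an invertible function. So it
has order at least $t$ along $\cZ$ at~$0$. Put
$\gamma'=\kappa\gamma\kappa^{-1}$. This element acts trivially on the orthogonal
complement of $\xi'_\sigma$ and~$L_\sigma$, so it preserves $\cZ\cap\cD$. It is
within $O(\delta)$ of~$\gamma$. We conclude:
\begin{itemize}
\item[($*$)] On $\cZ\cap\cD$, the function $f$ differs by $O(\delta)$ from a
function that has order at least $t$ at the point $\gamma'^{-1}(0)$.
\end{itemize}

Put $w_\sigma=x_\sigma-Q(u_\sigma)\theta'_\sigma$. Take $\cD$ so small that
$u\mapsto(w,z)$ is an isometric automorphism of~$\cD$. In these coordinates $\cZ$
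is the linear subspace given by $w_\sigma\in E'_\sigma\cap W^0_\sigma$. Choose
coordinates for $w$ on this subspace that range over a unit polydisc, and write
\[
f|_{\cZ}=\sum_\beta f_\beta(z)w^\beta,\qquad |f_\beta|\le1 .
\]

Write $\gamma^{-1}\xi=\lambda\xi+\zeta$, with $\zeta\in L$ and
$\lambda=(1-Q(\zeta)/d)^{1/2}$. Then
\[
\gamma'^{-1}\omega_\sigma=\omega_\sigma+c_\sigma
\bigl((\lambda_\sigma-1)\xi'_\sigma+\zeta_\sigma\bigr),\qquad
c_\sigma=\pair{\omega_\sigma}{\xi'_\sigma}/\sigma(d),
\]
and $|c_\sigma|\asymp1$. Thus $\gamma'^{-1}(0)$ lies on the sphere $w=0$, and its
$z$-coordinate is
\[
z_\sigma(\zeta)=\frac{c_\sigma\zeta_\sigma}
{1+c_\sigma(\lambda_\sigma-1)\pair{\xi'_\sigma}{\omega'_\sigma}} .
\]
Give $\zeta$ the $nk$ coordinates that come from a $\ZZ$-basis of
$\mathcal{O}_F^k$. There is a radius $r_1\in p^{\ZZ}$ such that
$\zeta\mapsto z(\zeta)$ maps the polydisc $|\zeta|\le r_1$ into~$\cD$. The image
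of $|\zeta|\le r_1/p$ contains a polydisc $|z|\le r_2$. The choices of $\cD$,
$r_1$ and $r_2$ only depend on the data of section~\ref{sec:cliff} and
\S\ref{coords}. We may thus assume from the outset that $\cK_p$ is so small that
$|\zeta|\le r_1/p$ for all $\gamma\in\Gamma_I$.

Let $|\beta|\le(1-\epsilon)t$. We apply lemma~\ref{schwarz} to
$f_\beta(z(\zeta))$, after rescaling $\zeta$, with $p^j=R$ and $b=\epsilon t$.
The vector $\gamma^{-1}\xi$ is a Lipschitz function of~$\zeta$. So by
proposition~\ref{collide} the points $\zeta$ meet a proportion at least
$cR^{-1/2}$ of the classes modulo~$R$. The hypothesis on Taylor coefficients
follows from~($*$), because $t\le N^C$ and $\nu$ is large. We obtain
\begin{equation}\label{tiny}
|f_\beta(z)|\le\exp(-ctR^{1/4})\qquad
\text{for }|z|\le r_2,\ |\beta|\le(1-\epsilon)t.
\end{equation}

\para{Proof of theorem~\ref{alg}.}
On $E'\otimes K_v$ we use the coordinates $(s,w)$, with
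$x_\sigma=s_\sigma\theta'_\sigma+w_\sigma$. The restriction of $h\Phi$ to $E'$ is
obtained from the terms of order at most $2t$ of $\sum f_\beta(z)w^\beta$ by the
substitution~\eqref{subst}. This substitution has bounded coefficients, and it
never lowers the degree in~$w$. Hence all coefficients of $h\Phi|_{E'}$ are at
most~$C^t$. By~\eqref{tiny}, those of degree at most $(1-\epsilon)t$ in $w$ are
at most $C^t\exp(-ctR^{1/4})$.

At the vector $y$ we have $|s|\ll1$ and $|w|\ll e^{-\rho}$. Since
$cR^{1/4}\ge\rho$, the estimate~\eqref{gain} follows. It holds for a set of $h$
of measure at least $1-\epsilon$. Together with~\eqref{away}, the product formula
gives
\[
0\le t(\alpha\rho-H^2)+CtH-\alpha(1-\epsilon)^2t\rho .
\]
Thus $H^2\le CH+2\epsilon\rho\le CH+2$, which is false for large~$\nu$. This
refutes the assumption of~\S\ref{aux}. \hfill$\square$

\section{Monodromy and applications}\label{sec:app}

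\readme
We study the monodromy of the variety given by theorem~\ref{alg}, and deduce
theorem~\ref{main}. We then prove the three results announced in the
introduction.

\para{}\label{monodromy}
Let $E'$ and $\Lambda$ be as in theorem~\ref{alg}. The germ
$\Psi_\Lambda(\cZ(E'))$ converges over~$\CC$, and it is a smooth branch of its
Zariski closure. Let $Z$ be the smooth locus of the normalisation of that
closure. The branch defines a point $o\in Z(\CC)$ above~$B_\Lambda$, and
$\dim Z>0$.

Near $o$, the Hodge filtration of the family over $Z$ is given by~\eqref{filu}.
In particular $F$ acts on the very general fibre. After replacing $Z$ by a finite
\'etale cover, we may assume that $F$ acts on the whole variation of Hodge
structure, and that the algebraic monodromy group is connected. Let
$\fg\subset\End_F(V^M)$ be its Lie algebra. We use two consequences of the
theorem of the fixed part (see~\cite{An92} and~\cite{Mo}): the algebra $\fg$ is a
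Hodge substructure, and the period map takes its values in a single orbit of the
algebraic monodromy group.

\para{Proof of theorem~\ref{main}.}\label{mainprf}
Suppose that $\xi\notin\End^0(A)$, and apply theorem~\ref{alg} with
$E^\sharp_\sigma=E_\sigma$. By assumption $\tau\notin\Sigma$. By~\eqref{filu},
the bundle $\Fil_\tau$ is flat near~$o$, and hence on all of~$Z$. So $\fg$
preserves $\Fil_\tau$ and its complex conjugate. The $F$-span of $\fg$ is
therefore a Hodge substructure of $\End_F(V)^{M^2}$ whose $\tau$-component has
type~$(0,0)$.

Since $\tau$ is faithful, $\fg$ has type~$(0,0)$. The monodromy group then
preserves a lattice and a definite form, so it is finite. On a finite cover of
$Z$, the period map is a holomorphic map to a bounded domain, and so it is
constant. This contradicts $\dim Z>0$. \hfill$\square$

\para{}\label{criterion}
Here is a criterion for faithfulness. Let $G\subset\mathrm{GL}_F(V)$ be the
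smallest $F$-subgroup whose Weil restriction contains the Hodge group of~$A$. It
is connected and reductive, and it stabilises every $F$-linear Hodge substructure
of $\End_F(V)$. The Hodge structure gives a circle in $G\otimes_\tau\RR$. If this
circle lies in no proper normal subgroup of $G\otimes_\tau\CC$, then $\tau$ is
faithful. Indeed, the kernel of the action of $G$ on a substructure is normal,
and it contains the circle when the $\tau$-component has type~$(0,0)$.

\begin{stmt}{Theorem}\label{K3}
Let $p$ be odd, and let $X$ be a polarised K3 surface over $\Qbar$ with good
reduction~$\bar X$ as a polarised surface. Let
$T\subset\mathrm{H}^2(X(\CC),\QQ)$ be the orthogonal complement of $\Pic(X)$.
Assume that the Hodge structure $T$ has endomorphism algebra~$\QQ$. Let
$\xi\in\Pic(\bar X)\otimes\Qtr$ be a class that is not in $\Pic(X)\otimes\Qtr$.
Then $\pair{\xi}{\eta}\ne0$ for all non-zero $\eta$ in the $\Qbar$-vector space
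$\Fil^1T_{\dR}$.
\end{stmt}
\begin{proof}
We use the Kuga--Satake construction over $\ZZ[1/2]$, in the form given by
Madapusi Pera~\cite{MP}. It provides a polarised abelian variety $A_0$ with good
reduction. The primitive part $W_0$ of $\mathrm{H}^2(X(\CC),\QQ(1))$ acts on
$\mathrm{H}_1(A_0(\CC),\QQ)$ by Clifford multiplication, through self-adjoint
operators. Moreover, the primitive part of $\Pic(\bar X)$ embeds in
$\End^0(\bar A_0)$, compatibly with the $\ell$-adic, crystalline and de Rham
realisations.

Let $F$ be a totally real number field that contains the coefficients of~$\xi$,
and let $\tau$ be its inclusion in~$\Qbar$. Put $A=A_0\otimes\mathcal{O}_F$ and
$W=W_0\otimes F$. After subtracting a multiple of the polarisation, $\xi$ is a
special element of $\End^0(\bar A)$. It is not in $\End^0(A)$: otherwise it would
be a Hodge class in $W$, and so lie in $\Pic(X)\otimes F$. The period in the
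statement is, up to sign, $\pair{\xi_\tau}{\eta}$. We choose $K$ so that $\eta$
is defined over~$K$.

By Zarhin~\cite{Za}, the Hodge group of $T$ is $\mathrm{SO}(T)$, and
$\dim T\ge3$. So the Hodge group of $A_0$ is $\Spin(T)$. The Hodge circle
projects non-trivially to each of its simple factors over~$\CC$.
By~\S\ref{criterion}, $\tau$ is faithful. Theorem~\ref{main} now shows that
$\tau\in\Sigma$. This proves the theorem for $\eta=\omega_\tau$.

Next let $\eta\in\Fil^1T_{\dR}$ be arbitrary, so that $\eta\perp\omega_\tau$.
Suppose that $\pair{\xi_\tau}{\eta}=0$. Apply theorem~\ref{alg} with
$E^\sharp_\tau=\eta^\perp/K\omega_\tau$, and with $E^\sharp_\sigma=E_\sigma$ for
$\sigma\ne\tau$. Use the notation of~\S\ref{monodromy}. Near $o$, the
$\tau$-component of the period map lies in the quadric of isotropic lines in
$\tilde W_\tau$ that are orthogonal to~$\eta$. By analytic continuation the same
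holds on the universal cover of~$Z$. Hence it holds on the whole orbit of the
period of $o$ under the algebraic monodromy group.

For $l\in L_\tau$, the direction $\omega_\tau\mapsto l$ is tangent to~$Z$,
by~\S\ref{germs}. It is therefore induced by an element of $\fg^{-1,1}$. Elements
of $\mathfrak{sp}^{-1,1}$ are determined by the tangent vectors that they induce.
So $\bar\omega_\tau l\in\fg_\CC$. The Hodge group normalises $\fg$, fixes $l$,
and acts irreducibly on $T_\tau\cong T\otimes\CC$. Hence $\fg_\CC$ contains all
products $xl$ with $x\in T_\tau$ and $l\in L_\tau$. These generate
$\mathfrak{so}(T_\tau\oplus L_\tau)$. The orbit of $\omega_\tau$ under the
corresponding group spans $T_\tau\oplus L_\tau$. We conclude that $\eta$ is
orthogonal to $T_\tau$, and so $\eta=0$.
\end{proof}

\begin{stmt}{Theorem}\label{RM}
Let $F$ be a totally real field. Let $A_1$ and $A_2$ be abelian varieties over
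$\Qbar$ of dimension $[F:\QQ]$, with embeddings $F\subset\End^0(A_i)$ and with
good reduction. Assume that they are not both of \textup{\textsc{cm}}~type. If
$\varphi\in\Hom^0_F(\bar A_1,\bar A_2)$ respects the Hodge filtrations at one
embedding of~$F$, then $\varphi\in\Hom^0_F(A_1,A_2)$.
\end{stmt}
\begin{proof}
Put $V_i=\mathrm{H}_1(A_i(\CC),\QQ)$, and choose $F$-linear polarisations. Since
$\dim_FV_i=2$, for $\psi\in\Hom_F(V_1,V_2)$ both $\psi^\dagger\psi$ and
$\psi\psi^\dagger$ are multiplication by the determinant of~$\psi$. So the
elements $\psi+\psi^\dagger$ form a Clifford system for $A_1\times A_2$, and
$\varphi+\varphi^\dagger$ is special.

The group $G$ of~\S\ref{criterion} is contained in $\SL_2\times\SL_2$. Each
projection is $\SL_2$ or a torus of rank~$1$, and at least one of them
is~$\SL_2$. By Goursat's lemma, $G$ is the product of its projections or the
graph of an isomorphism. At every embedding, the circle projects non-trivially to
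both factors. So every embedding is faithful, and theorem~\ref{main} applies.
\end{proof}

\begin{stmt}{Corollary}\label{GSp4}
Let $A$ be a polarised abelian variety over a number field~$K$. Assume that
$\End^0(A)=\End^0(A_{\Qbar})$ is a totally real field $F$, and that
$\dim A=2[F:\QQ]$. Let $v\mid p$ be a place of good reduction at which the
characteristic polynomial of Frobenius over $F$ is not a square. Then for every
embedding $\tau\colon F\to\bar{\QQ}_p$, the symplectic representation
$V_pA\otimes_{F\otimes\QQ_p,\tau}\bar{\QQ}_p$ of $\Gal(\bar K_v/K_v)$ is not an
orthogonal sum of two subrepresentations of dimension~$2$.
\end{stmt}
\begin{proof}
On a symplectic space of dimension~$4$, a self-adjoint operator of trace $0$ has
scalar square. These operators thus form a Clifford system. The group
$G\subset\mathrm{Sp}_4$ acts absolutely irreducibly, so it is $\mathrm{Sp}_4$ or
a form of $\mathrm{Sym}^3\SL_2$. The second case is impossible, because the
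circle has only two weights. Hence every embedding is faithful.

Let $\pi$ be the Frobenius endomorphism. Its $F$-linear trace $\mathrm{tr}_F\pi$
is determined by the traces of $a\pi$ for $a\in F$. So it is the same element of
$F$ in all realisations, and $\xi=\pi+\pi^\dagger-\frac12\mathrm{tr}_F\pi$ is
special.

Suppose that the representation decomposes as stated. By the crystalline
comparison theorem, $\HdR(A)_\tau\otimes\CC_p$ is then an orthogonal sum of two
$\pi$-stable planes, compatibly with the Hodge filtration. On each plane
$\pi+\pi^\dagger$ is a scalar. So $\xi$ preserves~$\Fil_\tau$. By
theorem~\ref{main} we get $\xi\in F$, and hence $\xi=0$. Thus $\pi$ has the same
trace and the same determinant on both planes, and its characteristic polynomial
is a square.
\end{proof}

\end{document}
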